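\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\tom}{\tilde\omega}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}

\begin{document}
\title[Generic nonuniqueness for 2D Euler with noise]{Generic nonuniqueness for the 2D Euler equations and its persistence under noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

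\begin{abstract}
For every large $p$, we prove that the 2D Euler equations in a bounded domain have several solutions for an open and dense set of initial vorticities in weak $L^p$. The same set works after adding any control and any additive or multiplicative noise which is Radonifying in $H^{1,q}$, $3p/4<q<p$: there are then two martingale solutions with mutually singular laws. In contrast with earlier constructions, nothing has to be tuned exactly. A chain of vortices carries one bit up from arbitrarily small scales and corrects errors at each step.
\end{abstract}
\maketitle

\section{Introduction}\label{s1}

A zero viscosity limit theorem has two parts: compactness, and identification of the limit. In dimension 2, an $L^q$ bound on the vorticity gives the first. The second rests on Yudovich's uniqueness theorem \cite{Yu}, which needs a bounded or almost bounded vorticity. This gap appears in the large deviation principle of Bessaih and Millet \cite{BM}. Their a priori bounds hold in the Sobolev spaces $H^{1,q}$, but the initial vorticity must be bounded so that the controlled Euler equation, which defines the rate function, has only one solution. The same gap appears for the stochastic Euler equations, whose solutions are known to exist in $H^{1,2}$ and $H^{1,q}$ \cite{BF,Bes,BP}. Whether noise can close it is a long-standing question; see \cite{Fl}.

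We study both problems through the equation
\begin{equation}\label{Euler}
du+\big[(u\cdot\nabla)u+\nabla\mathsf p\big]dt=G(t,u)\big(\varepsilon\,dW+h(t)\,dt\big),\qquad u(0)=\zeta,
\end{equation}
in a smooth, bounded, simply connected domain $D\subset\RR^2$, with $\nabla\cdot u=0$ in $D$ and $u\cdot n=0$ on $\partial D$. Here $W$ is a Wiener process, $h$ is a control and $\varepsilon\ge0$. The choice $\varepsilon=0$ gives the controlled equation of \cite{BM}, and $G=0$ gives the unforced Euler equations.

We show that noise of this type does not close the gap, and that nonuniqueness is the rule in the weak Lebesgue spaces. More precisely, for every large $p$ there is an \emph{open and dense} set $\mathcal U_p\subset L^{p,\infty}(D)$ with the following property (Theorem \ref{main}). If $\curl\zeta\in\mathcal U_p$ and $3p/4<q<p$, then for \emph{every} $\varepsilon$, $h$ and $G$ satisfying the usual growth and continuity conditions in $H^{1,q}$, equation \eqref{Euler} has two solutions in $H^{1,q}$ whose laws are mutually singular.

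Nonuniqueness with $L^p$ vorticity was first proved by Vishik \cite{Vi} for a specially designed force. The force was recently removed by Choi \cite{Ch}, by Hou, Qin, Song and Zhang \cite{H1,H2} and by Coiculescu \cite{Co}. These constructions use particular data, which are exact equilibria or are prepared so that one solution stays near an unstable configuration at infinitely many scales. A perturbation of the datum, or a noise, destroys this preparation. In the opposite direction, Galeati \cite{Ga} proved uniqueness for a residual set of velocities in $L^2$. His argument uses the density of smooth data, which fails in $L^{p,\infty}$. In the stochastic setting, a rough transport noise does restore uniqueness \cite{CM}, while the instability method has given nonuniqueness for the 3D Navier--Stokes equations with an additional force built from the noise \cite{HZZ}. We know of no earlier open set of nonuniqueness for solutions with $L^q$ vorticity, and of no earlier proof of nonuniqueness in this class for a general noise without an auxiliary force.

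Our datum contains a chain of ever smaller and faster unstable vortices, each of which excites the next larger one through its quadrupole field. This mechanism is that of \cite{Ch,H1}. Arrays of neutral two-layer radial vortices with an unstable second angular mode are used in \cite{H2}, the closest earlier work, and the smoothing of such vortices goes back to \cite{CFMS}. We also use the instability arguments of \cite{Gr,BGS}. The new idea is to give up the quiet solution. Each vortex is given an initial deformation of the same size as the signal it will receive, so that all the vortices become unstable in both solutions. The complex amplitude of a vortex is then, up to small errors, an explicit function of the amplitude of the previous one. We choose the deformation so that this function has \emph{two attracting fixed points}. The chain therefore transmits one bit and restores it at each scale. The other vorticity, the boundary, the control and the noise are all treated as one arbitrary small error. Viewing the passage from scale to scale as a dynamical system follows the work \cite{MR} on discrete models.

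The threshold for $p$ is not computed. Transport noise is not covered, and we do not decide which solution, if any, is selected by viscosity from a fixed datum.

Section \ref{s2} describes the model. Section \ref{s3} introduces the unstable vortex and the map with two attractors. Section \ref{s4} contains the a priori estimates on the chain, and Section \ref{s5} states and proves the nonuniqueness theorem. The spectral analysis and the construction of the unstable orbit are given in the Appendix.

\section{Description of the model}\label{s2}

\subsection{Notation}
Let $H$ be the space of divergence free fields in $L^2(D;\RR^2)$ tangent to $\partial D$. For $q\ge2$ let $H^{1,q}=H\cap W^{1,q}$, with the norm $\|\curl u\|_q$. The projection of $(u\cdot\nabla)u$ on $H$ is denoted by $B(u,u)$. The Biot--Savart operator $\cK_D$ of $D$ has a kernel $K_D$ such that
\begin{equation}\label{kernel}
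|K_D(x,z)|\le\frac{C}{|x-z|},\qquad |K_D(x,z)-K_D(x',z)|\le C|x-x'|\Big(\frac1{|x-z|^2}+\frac1{|x'-z|^2}\Big).
\end{equation}
It maps $L^{r,\infty}(D)$ into $C^{1-2/r}(\bar D)$ for $2<r<\infty$.

We identify $\RR^2$ with $\CC$ and write $B_R=B(0,R)$. The Biot--Savart operator $\cK$ of the plane is given by
\[
\overline{\cK f(x)}=\frac1{2\pi i}\int\frac{f(z)}{x-z}\,dz ,
\]
where $dz$ is Lebesgue measure. The kernel of $\cK_D-\cK$ is smooth in $D\times D$. We write $\|f\|_{-1}=\|\cK f\|_2$ for the norm of $\dot H^{-1}(\RR^2)$, and we use the classical bounds
\begin{equation}\label{interp}
\|\cK f\|_\infty^2\le C\|f\|_1\|f\|_\infty,\qquad \|\cK f\|_\infty^2\le C\|f\|_{-1}\|f\|_\infty .
\end{equation}
For bounded initial vorticity, the unforced Euler equations have a unique solution; its velocity is log-Lipschitz and its vorticity is transported by a measure preserving flow \cite{Yu}. For a given $u\in L^\infty(0,T;H^{1,q})$, the transport equation $\partial_tf+u\cdot\nabla f=0$ has a unique bounded solution for each bounded datum \cite{DL}.

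\subsection{Stochastic driving force}
Let $W$ be a cylindrical Wiener process on a separable Hilbert space $H_0$, and let $R(H_0,E)$ be the space of Radonifying operators from $H_0$ to a Banach space $E$. For $q,m\ge2$ and $\Psi$ predictable, the Burkholder--Davis--Gundy inequality reads (see \cite{BP} and \cite[Section 6.2]{BM})
\begin{equation}\label{BDG}
\EE\sup_{s\le t}\Big\|\int_0^s\Psi\,dW\Big\|_q^m\le C\,\EE\Big(\int_0^t\|\Psi\|^2_{R(H_0,L^q)}ds\Big)^{m/2}.
\end{equation}

\subsection{Assumptions}
Fix $T>0$, $\varepsilon\ge0$ and $h\in L^2(0,T;H_0)$. The following condition is of the same type as (C1) and (C3q) in \cite{BM}. It holds for every additive Wiener noise with values in $H^{1,q}$.

\smallskip
\noindent\textbf{Condition (Cq):} {\it The map $G:[0,T]\times H^{1,q}\to R(H_0,H^{1,q})$ is measurable, and\\
{\bf (i)} $\|G(t,u)\|_{R(H_0,H^{1,q})}\le C(1+\|u\|_{H^{1,q}})$;\\
{\bf (ii)} if $t_j\to t$, $u_j\to u$ in $H$ and $(u_j)$ is bounded in $H^{1,q}$, then $G(t_j,u_j)\to G(t,u)$ in $R(H_0,H)$.}
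\smallskip

A \emph{martingale solution in $H^{1,q}$} is a filtered probability space carrying a cylindrical Wiener process $W$ and an adapted process $u$ with paths in $C([0,T];H)\cap L^\infty(0,T;H^{1,q})$, such that a.s., for all $t$,
\[
u(t)=\zeta-\int_0^tB(u,u)\,ds+\int_0^tG(s,u)\big(\varepsilon\,dW+h\,ds\big).
\]

\section{An unstable vortex and a map with two attractors}\label{s3}

Write $y=re^{i\vartheta}$. If $\Om\in C_c^\infty(\RR^2)$ is radial with mean zero, then $V=\cK\Om$ is a steady Euler flow which is tangent to circles and vanishes outside any disc containing $\supp\Om$. The linearized operator is $\cL f=-V\cdot\nabla f-\cK f\cdot\nabla\Om$. The next two propositions are proved in the Appendix.

\begin{proposition}\label{linear}
There exist such a profile $\Om\in C^\infty_c(B_{3/2})$, a number $\mu$ with $\sigma:=\Rea\mu>1/11$ and $\Ima\mu<0$, and functions $\phi=\phi_0(r)e^{2i\vartheta}\in C_c^\infty(B_{3/2})$ and $\chi\in\dot H^1$, such that $\cL\phi=\mu\phi$, $\int\bar\phi\,y^2dy\neq0$, and for real $f$ and $s\ge0$
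\begin{equation}\label{semigroup}
\big\|e^{s\cL}f-2\Rea\big(e^{\mu s}\langle f,\chi\rangle\phi\big)\big\|_{-1}\le Ce^{s/14}\|f\|_{-1}.
\end{equation}
For a divergence free field $e$ set $\Gamma(e)=-\langle e\cdot\nabla\Om,\chi\rangle$. There is $c_*\ne0$ such that $\Gamma(e)=c_*E$ whenever $e(y)=\overline{Ey}$ with $E\in\CC$.
\end{proposition}

\begin{proposition}\label{orbit}
There are $\delta_0>0$ and a continuous family $\Om_\alpha(s,y)$, $\alpha\in\CC$, $s\in\RR$, of even, compactly supported, mean zero $C^2$ solutions of the vorticity equation in the plane, such that $\Om_0=\Om$ and
\begin{equation}\label{sym}
\Om_{\alpha e^{\mu s'+i\varphi}}(s,y)=\Om_\alpha(s+s',e^{i\varphi/2}y),\qquad s',\varphi\in\RR .
\end{equation}
If $|\alpha|e^{\sigma s}\le\delta_0$, then $\supp\Om_\alpha(s)\subset B_2$ and
\begin{equation}\label{tangent}
\big\|\Om_\alpha(s)-\Om-2\Rea(\alpha e^{\mu s}\phi)\big\|_{C^1}\le C|\alpha|^2e^{2\sigma s}.
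\end{equation}
\end{proposition}

Set $Q_\alpha(s)=\int\Om_\alpha(s,y)\,y^2dy$ and $\xi=|\alpha|e^{\sigma s}$. By \eqref{interp} and \eqref{tangent},
\begin{equation}\label{Qbound}
\|\cK\Om_\alpha(s)-V\|_\infty\le C\min(1,\xi),\qquad |Q_\alpha(s)|\le C\min\big(\xi,(1+\log_+\xi)^2\big).
\end{equation}
The second bound uses the first, which confines $\supp\Om_\alpha(s)$ to a ball of radius $C(1+\log_+\xi)$. Hence $\hat Q(z)=\int_\RR e^{-zs}Q_1(s)ds$ is holomorphic for $0<\Rea z<\sigma$. Since $\int\bar\phi\,y^2dy\ne0$, the function $Q_1$ is not identically zero, and neither is $\hat Q$. Thus $\hat Q(\theta\mu)\neq0$ for all $\theta\in(0,1)$ outside a discrete set.

Every $a\in\CC\setminus\{0\}$ can be written $a=e^{-\mu s+i\varphi}$ with a unique $s\in\RR$ and a unique $\varphi$ modulo $2\pi$. Define
\[
J_\theta(a)=e^{-\theta\mu s-i\varphi}.
\]
This map is multiplicative, and \eqref{sym} gives
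\begin{equation}\label{Laplace}
\int_\RR e^{-\mu s}Q_\alpha(s/\theta)\,ds=\theta\,\hat Q(\theta\mu)\,J_\theta(\alpha).
\end{equation}

\begin{lemma}\label{bistable}
There exist $b\in\CC$, $\psi\in\RR$, $\theta_0,\epsilon_0>0$, two points $a_\pm$ and disjoint compact sets $U_\pm\subset\CC\setminus\{0\}$ containing $B(a_\pm,\epsilon_0)$, such that the map $\mathcal F_\theta(a)=b+e^{i\psi}J_\theta(a)$ satisfies
\[
\mathcal F_\theta(U_\pm)+B_{\epsilon_0}\subset U_\pm\qquad\text{for }0\le\theta\le\theta_0 .
\]
\end{lemma}

\begin{proof}
Write $-\Ima\mu/\sigma=\tan\varphi_0$ with $\varphi_0\in(0,\pi/2)$. The angle $\varphi$ associated with $a$ is $\arg a+\tan\varphi_0\log|a|$. For $A>1$ let $g(y)$ be this angle at $A+e^{iy}$, with the principal argument. Then
\[
g'(y)=\frac{1+A\cos y-A\tan\varphi_0\sin y}{|A+e^{iy}|^2}
\]
vanishes at $y_\pm=\pi-\varphi_0\pm\arccos(A^{-1}\cos\varphi_0)$. As $A\downarrow1$ we have $y_+\to\pi$ and $g(y_+)\to-\infty$, whereas $g(y_-)$ stays bounded. By continuity there are $A>1$ and $\psi$ such that $y_\pm+g(y_\pm)=-\psi$ modulo $2\pi$ for both signs.

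Put $b=Ae^{i\psi}$ and $a(y)=e^{i\psi}(A+e^{iy})$. The map $\mathcal F_0$ takes its values on the circle $\{a(y)\}$, and $\mathcal F_0(a(y))=a(-\psi-g(y))$. So $a_\pm=a(y_\pm)$ are distinct fixed points at which the derivative along the circle vanishes. Hence $D\mathcal F_0(a_\pm)^2=0$, and $D\mathcal F_0(a_\pm)$ has norm at most $1/4$ for a suitable Euclidean norm on $\RR^2$. Let $U_\pm$ be a small closed ball around $a_\pm$ in that norm. Then $\mathcal F_0$ maps $U_\pm$ into its interior, and $\mathcal F_\theta\to\mathcal F_0$ uniformly on $U_\pm$ as $\theta\to0$.
\end{proof}

\section{A priori bounds for a chain of vortices}\label{s4}

\subsection{The chain}
Three constants are chosen in the following order. First $\theta\le\min(\theta_0,1/10)$ is fixed, with $\hat Q(\theta\mu)\ne0$ and
\begin{equation}\label{theta}
10\,\theta\le c,\qquad 20\,C_0\theta\le\sigma .
\end{equation}
Here $c>0$ and $C_0$ depend only on $\Om$; they appear in \eqref{close} and \eqref{outer} below. Then $\tau\ge1$ is taken large. Finally $p$ is taken large, and we set
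\[
\beta=2/p,\qquad\rho=\theta^{1/\beta},\qquad L=\log(1/\rho).
\]
Constants $C$ may depend on $\theta$ and $\tau$ but not on $p$, and $o(1)$ refers to $p\to\infty$. Define $z\in\CC$ with $|z|=L$, and $s_*\in\RR$, by
\begin{equation}\label{gamma}
\gamma:=-\frac{3c_*\hat Q(\theta\mu)\,\rho^4}{2\pi i\,(1-\rho)^4z^4}=e^{i\psi}e^{-(1-\theta)\mu s_*}.
\end{equation}
The modulus of this identity determines $s_*$, and its argument is matched by the direction of $z$. Put $\eta=e^{-\mu s_*}$ and $\bar s=s_*+\tau$. For large $p$,
\begin{equation}\label{eta}
\gamma J_\theta(\eta a)=\eta\,e^{i\psi}J_\theta(a),\qquad\rho^{9/2}\le|\eta|\le\rho^4,\qquad\bar s\le CL .
\end{equation}
The vortex of level $k$ has radius $r_k=\rho^k$, amplitude $\lambda_k=\theta^{-k}=r_k^{-\beta}$ and center $x_k=r_kz$. Set
\[
\Xi_k^a(x)=\lambda_k\,\Om_{\eta a}\Big(0,\frac{x-x_k}{r_k}\Big),\qquad\Xi=\sum_{k\ge0}\Xi_k^b,\qquad\Xi^{N,\pm}=\sum_{0\le k<N}\Xi_k^b+\Xi_N^{a_\pm}.
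\]
These functions are bounded in $L^{p,\infty}$ uniformly in $N$, and $\Xi^{N,\pm}\to\Xi$ in $L^q$ for $q<p$.

Let $u$ be a bounded divergence free field on $[0,t_0]\times\RR^2$, log-Lipschitz in space uniformly in time. Let $\om_0,\dots,\om_N$ be the terms of $\Xi^{N,\pm}$ transported by $u$, let $Y(t)$ be the trajectory issued from $0$, and put $v=u-\sum_k\cK\om_k$. We assume no equation for $v$, only the following bound, in which $\delta=\rho^{10}\bar s^{-1/\beta}$.

\smallskip
\noindent\textbf{Condition (V):} {\it For $t\le t_0$ and $|x-Y(t)|\le3L$,}
\[
|v(t,x)-v(t,Y(t))|\le\delta\big(|x-Y(t)|+t^{1/\beta}\big)^{1-\beta}.
\]

Each vortex is observed in its own moving frame. Let $g_k=u-\cK\om_k$, let $\dot X_k=g_k(t,X_k)$ with $X_k(0)=x_k$, and set
\[
\tom_k(s,y)=\frac{\om_k(t,X_k+r_ky)}{\lambda_k},\qquad e_k(s,y)=\frac{g_k(t,X_k+r_ky)-g_k(t,X_k)}{\lambda_kr_k},\qquad t=\frac s{\lambda_k}.
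\]
Then
\begin{equation}\label{frame}
\partial_s\tom_k+(\cK\tom_k+e_k)\cdot\nabla\tom_k=0 .
\end{equation}
Let $R_0$ be a large constant depending only on $\Om$ and $U_\pm$, and let $R=R_0(1+\tau)+1$.

\begin{definition}
Level $k$ \emph{carries} $a\in\CC$ if, for $0\le s\le\bar s$,
\[
\|\tom_k(s)-\Om_{\eta a}(s)\|_\infty\le\rho^c,\qquad\supp\tom_k(s)\subset B_{R_0(1+(s-s_*)_+)} .
\]
\end{definition}

\begin{theorem}\label{chain}
Let $p$ be large and assume {\bf (V)}. Then every level $n\le N$ such that $\bar s/\lambda_n\le t_0$ carries some $a\in U_\pm$, the sign being that of $\Xi^{N,\pm}$.
\end{theorem}

We argue by downward induction on $n$. Rescale space by $r_n$ and time by $1/\lambda_n$, and shift the indices so that level $n$ becomes level $0$. The larger vortices now have indices $-n\le k<0$. Condition (V) gives
\begin{equation}\label{Vscaled}
|v(s,x)-v(s,Y)|\le\rho^{10}(1+|x-Y|)^{1-\beta}\qquad\text{for }s\le\bar s,\quad|x-Y|\le3Lr_{-n}.
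\end{equation}
If $n<N$, the induction hypothesis is that level $1$ carries some $a'\in U_\pm$. If $n=N$, we set $\om_1=0$. We write $\tom=\tom_0$ and $e=e_0$.

\subsection{The field exerted on one vortex}
Level $1$ reaches an amplitude of order one at the time $s_0=\theta s_*$. Define
\[
\kappa_0(s)=e^{-\sigma s/2}+e^{-\sigma|s-s_0|/2},\qquad P(s)=|\eta|e^{\sigma s}\kappa_0(s),\qquad Z(s)=\sup_{s'\le s}\|\tom(s')-\Om\|_\infty .
\]
The function $P$ is increasing, $P(s)\ge|\eta|e^{\sigma s/2}$, and $P(\bar s)\le\rho$. Moreover $Z\le C$. Finally set
\[
E_*(s)=\frac{\gamma\,Q_{\eta a'}(s/\theta)}{c_*\theta\,\hat Q(\theta\mu)}\quad\text{if }n<N,\qquad E_*=0\quad\text{if }n=N .
\]

\begin{proposition}\label{field}
There are $C_1$, independent of $\tau$, and $\epsilon_\tau$, tending to $0$ as $\tau\to\infty$, with the following property. We have $|E_*|\le C_1P$ on $[0,\infty)$. If $s_1\le\bar s$ and $\supp\tom(s)\subset B_R$ for $s\le s_1$, then there is $E:[0,s_1]\to\CC$ such that
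\[
|E|\le C_1P,\qquad|E-E_*|\le(\epsilon_\tau+o(1))P,\qquad\sup_{|y|\le R}|e(s,y)-\overline{E(s)y}|\le o(1)(P+\rho Z).
\]
\end{proposition}

\begin{proof}
Let $\om'=\sum_{k\ge1}\om_k$. The $L^1$ and $L^\infty$ norms of each $\om_k$ are conserved, so \eqref{interp} gives
\begin{equation}\label{mass}
\|\om'\|_1\le C\rho^2,\qquad\|\om'-\om_1\|_1\le C\rho^4,\qquad\sum_{k\ge1}\|\cK\om_k\|_\infty\le C\rho,
\end{equation}
with constants independent of $\tau$. For $k\le0$ let $Z_k(s)$ be the supremum of $\|\tom_k-\Om\|_\infty$ up to the current time $s$ of level $0$, and let $Z^-=\max_{k<0}Z_k\le C$. We work on the maximal subinterval of $[0,s_1]$ containing $0$ on which
\begin{align}
\supp\om_k&\subset B(X_k,3r_k),&|X_k-X_0-(x_k-x_0)|&\le Lr_k/10\quad(k<0),\label{G1}\\
\supp\om'\cup\{Y\}&\subset B(X_1,\rho L^2),&|X_1-X_0-(x_1-x_0)|&\le L/10,\label{G2}
\end{align}
and we improve these bounds strictly. They imply that each level $k\le0$ is at distance at least $Lr_k/2$ from all smaller levels.

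\smallskip
\noindent{\bf Step 1:} (Positions.) A neutral radial vortex induces no velocity outside its support. Hence, for $k\le0$ and $d=|x-X_k|\ge Lr_k/4$,
\begin{equation}\label{far}
|\cK\om_k(x)|+d\,|\nabla\cK\om_k(x)|\le C\lambda_kr_k^2Z_k/d .
\end{equation}
For $k<0$ we estimate $\dot X_k-\dot X_0$ as follows. Use the gradient bound in \eqref{far} for the levels $j<k$, the velocity bound for $k\le j\le0$, \eqref{mass} for $\om'$ and \eqref{Vscaled} for $v$. This gives $|\dot X_k-\dot X_0|\le Cr_k/L$. In the same way $|\dot X_1-\dot X_0|\le C/L$. Since $\bar s\le CL$, the right-hand inequalities in \eqref{G1} and \eqref{G2} improve to $Cr_k$ and $C$.

For $x,x'\in B(X_1,\rho L^2)$, \eqref{far} and \eqref{Vscaled} give
\begin{equation}\label{osc}
\big|(u-\cK\om')(x)-(u-\cK\om')(x')\big|\le CL^{-2}(Z+Z^-)|x-x'|+C\rho^{10}.
\end{equation}
A particle of this ball thus moves relative to $X_1$ at speed at most $C'\rho+CL^{-2}|x-X_1|$, with $C'$ independent of $\tau$. By Gronwall's lemma, $\supp\om'$ and $Y$ stay within $CL\rho$ of $X_1$, which improves \eqref{G2}. Starting the same estimate at time $s_0$, we find that $\supp\tom_1(s')$ lies in a ball of radius $C''(1+s'-s_*)$ for $s'\ge s_*$, with $C''$ independent of $\tau$.

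\smallskip
\noindent{\bf Step 2:} (The quadrupole of level $1$.) Set
\[
E(s)=\frac{\gamma}{c_*\theta\,\hat Q(\theta\mu)}\int\tom_1(s/\theta,y)\,y^2dy ,
\]
and recall that $|\gamma|=|\eta|e^{\sigma s_0}=|\eta|^{1-\theta}$. By \eqref{Qbound}, $|E_*|$ is at most a constant times $|\gamma|e^{\sigma(s-s_0)/\theta}$ for $s\le s_0$, and a constant times $|\gamma|(1+(s-s_0)/\theta)^2$ for $s\ge s_0$. Both quantities are bounded by a multiple of $P$ which does not depend on $\tau$.

For $s\le s_0+\theta\tau$, the induction hypothesis and \eqref{theta} give
\[
|E-E_*|\le C|\gamma|\rho^c\le C\rho^{c-5\theta}P=o(1)P .
\]
For $s\ge s_0+\theta\tau$, Step 1 bounds $|E|+|E_*|$ by a constant independent of $\tau$ times
\[
|\gamma|\Big(1+\frac{s-s_0}\theta\Big)^2\le\Big(1+\frac{s-s_0}\theta\Big)^2e^{-\sigma(s-s_0)/2}P .
\]
This proves the assertions on $E$ and $E_*$.

\smallskip
\noindent{\bf Step 3:} (The field of the smaller vortices.) Let $M_j=\int\om'(x)(x-X_1)^jdx$. We have $M_0=0$ and $M_1(0)=0$. Self-interaction does not change $M_1$, so $\dot M_1=\int\om'\,(u-\cK\om')\,dx$. By \eqref{mass} and \eqref{osc},
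\[
|M_1|\le CL\big(\rho^3(Z+Z^-)+\rho^{12}\big).
\]
The levels $k\ge2$ contribute at most $C\rho^6L^4$ to $M_2$, and $\int|\om'||x-X_1|^3dx\le C\rho^5L^6$. By \eqref{eta}, both quantities are $o(1)P$. We expand the Cauchy kernel around $X_1$ and use \eqref{gamma}. For $d=|x-X_1|\ge L/4$, the derivative of the holomorphic function $\overline{\cK\om'}$ is
\begin{equation}\label{debris}
\big(\overline{\cK\om'}\big)'(x)=E(s)\Big(\frac{x_0-x_1}{x-X_1}\Big)^4+O\Big(\frac{L^3}{d^3}\big[o(1)P+\rho^3(Z+Z^-)\big]\Big).
\end{equation}

\smallskip
\noindent{\bf Step 4:} (The larger vortices.) For $k<0$, the function $f=\tom_k-\Om$ is transported with the source $-(\cK f+e_k)\cdot\nabla\Om$, and it is supported in $B_3$. In the time variable of level $0$,
\begin{equation}\label{outer}
\frac d{ds}\|f\|_\infty\le C_0\lambda_k\big(\|f\|_\infty+\sup_{B_3}|e_k|\big),\qquad\lambda_k\le\theta,
\end{equation}
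where $C_0$ depends only on $\Om$. By \eqref{far}, \eqref{debris} and \eqref{Vscaled},
\[
\lambda_k\sup_{B_3}|e_k|\le CL^{-2}Z^-+C\rho^2(Z+P)+\rho^9 .
\]
Now $Z^-(0)\le C|\eta|$ and $2C_0\theta\le\sigma/10$, while $e^{\sigma\bar s/10}\le\rho^{-1/2}$. Gronwall's lemma yields
\begin{equation}\label{Zminus}
Z^-\le C(P+\rho Z)\le C\rho .
\end{equation}
As $V$ is tangent to circles, the radius of $\supp\tom_k$ grows by at most $C\rho L$. This improves \eqref{G1}, so all the above estimates hold on $[0,s_1]$.

\smallskip
\noindent{\bf Step 5:} (Conclusion.) For $x\in B(X_0,R)$, Step 1 gives $(x_0-x_1)/(x-X_1)=1+O(1/L)$. By \eqref{debris}, the contribution of $\om'$ to $e(s,y)$ is therefore $\overline{E(s)y}+o(1)(P+\rho Z)$. The larger vortices contribute at most $CL^{-2}Z^-$, by \eqref{far}, and $v$ contributes at most $\rho^9$. We conclude by \eqref{Zminus}.
\end{proof}

\subsection{Proof of Theorem \ref{chain}}
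We have $\tom(0)=\Om_{\eta a_0}(0)$, where $a_0=b$ if $n<N$ and $a_0=a_\pm$ if $n=N$. Let $\delta_1>0$ be a small constant and define $S$ by $|\eta|e^{\sigma S}=\delta_1$. Thus $s_*-S$ is a constant and $s_0\le S/8$. Put $F(s)=\sup_{B_3}|e(s)|$. As long as Proposition \ref{field} applies,
\begin{equation}\label{F}
F\le(3C_1+1)(P+\rho Z),\qquad\int_0^sF\le C\rho L .
\end{equation}

For $\alpha\in\CC$ let $d=\tom-\Om_\alpha$ and $w=\cK d$. By \eqref{frame},
\begin{equation}\label{diff}
\partial_sd+(\cK\tom+e)\cdot\nabla d=-(w+e)\cdot\nabla\Om_\alpha .
\end{equation}
Suppose that $|\alpha|e^{\sigma s}\le\delta_0$ and $\supp\tom(s)\subset B_3$. Then \eqref{diff} and the second bound in \eqref{interp} give
\begin{equation}\label{strong}
\frac d{ds}\|d\|_\infty\le\frac\sigma4\|d\|_\infty+C\big(\|d\|_{-1}+F\big).
\end{equation}
Equation \eqref{diff} can also be written
\begin{equation}\label{weak}
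\partial_sd=\cL d-e\cdot\nabla\Om-\nabla\cdot\mathcal N,\qquad\mathcal N=(\cK\Om_\alpha-V+w+e)\,d+(w+e)(\Om_\alpha-\Om),
\end{equation}
and
\begin{equation}\label{N}
\|\mathcal N\|_2\le C\big(|\alpha|e^{\sigma s}+\|d\|_\infty+F\big)\|d\|_\infty+C|\alpha|e^{\sigma s}F .
\end{equation}
In Steps 1 and 2, the constants do not depend on $\delta_1$.

\smallskip
\noindent{\bf Step 1:} (Upper bound.) Take $\alpha=0$. Suppose that $Z\le C_2|\eta|e^{\sigma s}$ and $\supp\tom\subset B_3$ on an initial subinterval of $[0,S]$. For large $p$, \eqref{F} and \eqref{N} give on this interval
\[
F\le C|\eta|e^{\sigma s},\qquad\int e^{-\sigma s}F\,ds\le C|\eta|,\qquad\int e^{-\sigma s}\|\mathcal N\|_2\,ds\le C|\eta|(1+C_2^2\delta_1),
\]
with $C$ independent of $C_2$. Duhamel's formula for \eqref{weak}, with \eqref{semigroup}, bounds $\|d\|_{-1}$ by $C|\eta|e^{\sigma s}(1+C_2^2\delta_1)$. By \eqref{strong}, a bound of the same form holds for $\|d\|_\infty$. The radius of the support grows by at most $CC_2\delta_1+o(1)$. Choosing $C_2$ large and then $\delta_1$ small improves both assumptions. Hence
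\begin{equation}\label{upper}
Z(s)\le C_2|\eta|e^{\sigma s}\quad\text{and}\quad\supp\tom(s)\subset B_3\qquad\text{for }s\le S .
\end{equation}

\smallskip
\noindent{\bf Step 2:} (Comparison with an unstable orbit.) Now take
\begin{equation}\label{alpha}
\alpha=\eta a_0+\int_0^Se^{-\mu s}\,\Gamma(e(s))\,ds .
\end{equation}
Then $|\alpha|\le C|\eta|$. Decreasing $\delta_1$, we have $|\alpha|e^{\sigma S}\le\delta_0$ and $\|d\|_\infty\le C|\eta|e^{\sigma s}$ on $[0,S]$. By \eqref{tangent}, $d(0)=2\Rea((\eta a_0-\alpha)\phi)+O(|\eta|^2)$. In Duhamel's formula, the choice \eqref{alpha} therefore leaves
\begin{equation}\label{duhamel}
\frac{\|d(s)\|_{-1}}{Ce^{\sigma s}}\le|\eta|^2+\int_s^Se^{-\sigma s'}F\,ds'+e^{-\sigma s}\int_0^se^{(s-s')/14}F\,ds'+\int_0^Se^{-\sigma s'}\|\mathcal N\|_2\,ds' .
\end{equation}
Let $\Theta=\sup_{S/2\le s\le S}\|d(s)\|_\infty/(|\eta|e^{\sigma s})$. We have $F\le C|\eta|e^{\sigma s}(\kappa_0+\rho)$, and $\kappa_0(s)\le2e^{-\sigma S/32}$ for $s\ge3S/16$. Also $e^{-\sigma S}\le\rho^3$ and $\sigma>1/14$. Hence there is $c\in(0,1/4)$, depending only on $\sigma$, such that for $s\in[S/4,S]$ the first three terms on the right of \eqref{duhamel}, and also $e^{-\sigma s}F(s)$, are at most $C\rho^{2c}|\eta|$. For the last term we split the integral at $S/2$. By \eqref{N} and \eqref{F}, it is at most $C|\eta|(\rho L+\delta_1\Theta)$.

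Integrating \eqref{strong} from $S/4$, we obtain $\Theta\le C\rho^{2c}+C\delta_1\Theta$. We fix $\delta_1$ so that $C\delta_1\le1/2$. On $[0,S/2]$ we have $\|d\|_\infty\le C|\eta|^{1/2}$. Thus
\begin{equation}\label{close}
\|d(s)\|_\infty\le C\rho^{2c}\qquad\text{for }s\le S .
\end{equation}

\smallskip
\noindent{\bf Step 3:} (Identification of the amplitude.) By Propositions \ref{linear} and \ref{field},
\[
|\Gamma(e)-c_*E_*|\le|c_*|\epsilon_\tau P+o(1)(P+\rho Z).
\]
We have $\int_0^\infty e^{-\sigma s}P\,ds\le6|\eta|/\sigma$ and, by \eqref{upper}, $\int_0^Se^{-\sigma s}\rho Z\,ds=o(|\eta|)$. The integral of $e^{-\sigma s}|E_*|$ over $[S,\infty)$ is $o(|\eta|)$ because $|E_*|\le C_1P$. Over $(-\infty,0]$ it is at most $C|\gamma||\eta|$, by \eqref{Qbound}. For $n<N$, \eqref{Laplace} and \eqref{eta} give
\[
\int_\RR e^{-\mu s}c_*E_*(s)\,ds=\gamma J_\theta(\eta a')=\eta\,e^{i\psi}J_\theta(a').
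\]
Therefore $a=\alpha/\eta$ lies within $6|c_*|\epsilon_\tau/\sigma+o(1)$ of $\mathcal F_\theta(a')$ if $n<N$, and of $a_\pm$ if $n=N$. We fix $\tau$ so that $6|c_*|\epsilon_\tau/\sigma<\epsilon_0/2$. By Lemma \ref{bistable}, $a\in U_\pm$.

\smallskip
\noindent{\bf Step 4:} (The nonlinear phase.) The interval $[S,\bar s]$ has constant length. On it, $\Om_{\eta a}(s)$ is bounded in $C^1$ and supported in $B_R$, provided $R_0$ is large. As long as $\supp\tom\subset B_R$, Proposition \ref{field} gives $\sup_{B_R}|e|\le C\rho$, and \eqref{diff} gives
\[
\frac d{ds}\|d\|_\infty\le C(\|d\|_\infty+\rho).
\]
With \eqref{close}, we get $\|d\|_\infty\le C\rho^{2c}\le\rho^c$. By \eqref{Qbound}, the radial speed of a particle of $\supp\tom$ is at most $C_3\min(1,e^{\sigma(s-s_*)})+o(1)$, where $C_3$ depends only on $\Om$ and $U_\pm$. Taking $R_0$ large in terms of $C_3$, the support stays in $B_{R_0(1+(s-s_*)_+)}\subset B_{R-1}$. So the estimates hold up to time $\bar s$, and level $0$ carries $a$. This completes the induction. \qed

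\section{Nonuniqueness}\label{s5}

\begin{theorem}\label{main}
There is $p_0<\infty$ such that, for every $p\ge p_0$, some open and dense set $\mathcal U_p\subset L^{p,\infty}(D)$ has the following property. Let $\curl\zeta\in\mathcal U_p$ and $3p/4<q<p$. Let $G$ satisfy {\bf (Cq)}, and let $\varepsilon\ge0$ and $h\in L^2(0,T;H_0)$. Then \eqref{Euler} has two martingale solutions in $H^{1,q}$ whose laws are mutually singular on $[0,t]$ for every $t\in(0,T]$. If $\varepsilon=0$, they can be taken deterministic. If $G=0$, their vorticities are also bounded in $L^{p,\infty}$.
\end{theorem}

The set $\mathcal U_p$ does not depend on $q$, $G$, $\varepsilon$, $h$ or $T$. Since $L^{p,\infty}(D)$ is continuously and densely embedded in $L^q(D)$ for $q<p$, the theorem has the following consequence.

\begin{corollary}
Let $q\ge p_0$ and let $G$ satisfy {\bf (Cq)}. Then uniqueness in law for \eqref{Euler} fails in $H^{1,q}$ for a dense set of initial velocities in $H^{1,q}$. The same holds for every $q\ge2$ if $G$ satisfies the condition for all large exponents.
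\end{corollary}

By the Yamada--Watanabe theorem \cite{Ku}, pathwise uniqueness fails as well. Taking $\varepsilon=0$, we also see that the solution map $h\mapsto u_h$, on which the rate function of \cite{BM} is built, is multivalued at every control $h$ when $\curl\zeta\in\mathcal U_p$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $p_0>4$ be such that Theorem \ref{chain} holds for $p\ge p_0$. We increase $p_0$ once more in Step 4. Fix $p\ge p_0$; from now on, constants may depend on $p$.

\smallskip
\noindent{\bf Step 1:} (The set $\mathcal U_p$.) Let $\om_*\in L^{p,\infty}(D)$ and $\kappa\in(0,1)$. Since $|\om_*|^3$ is integrable, the maximal theorem provides $x_*\in D$ such that
\begin{equation}\label{maximal}
\int_{B(x_*,\ell)\cap D}|\om_*|^3dx\le C\ell^2\qquad\text{for all }\ell>0 .
\end{equation}
Let $r>0$ and $\delta'\in(0,1)$ be small numbers, fixed in Step 3 in terms of $p$, $D$, $\om_*$, $x_*$ and $\kappa$. Set
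\[
\Xi_*(x)=\kappa\,r^{-\beta}\,\Xi\big((x-x_*)/r\big),
\]
and define $\Xi_*^{N,\pm}$ from $\Xi^{N,\pm}$ in the same way. Let $\mathcal U_p$ be the union, over all $\om_*$ and $\kappa$, of the open balls of $L^{p,\infty}$ with center $\om_*+\Xi_*$ and radius $\delta'\kappa$. It is open. It is dense because $\|\Xi_*\|_{p,\infty}=\kappa\|\Xi\|_{p,\infty}$. Thus we may write
\[
\curl\zeta=\om_*+\Xi_*+\om_{**},\qquad\|\om_{**}\|_{p,\infty}<\delta'\kappa .
\]

\smallskip
\noindent{\bf Step 2:} (Two approximating sequences.) Fix a sign. Let $\zeta_N$ have the bounded vorticity
\[
\om_*1_{|\om_*|\le N}+\Xi_*^{N,\pm}+\om_{**}1_{|\om_{**}|\le N}.
\]
Then $\zeta_N\to\zeta$ in $H^{1,q}$. Let $A_N$ be the conditional expectation on the partition of $D$ by a grid of mesh $2^{-N}$, and let $I_N=\cK_DA_N\curl$. This operator is a contraction of $H^{1,q}$ whose range consists of fields with bounded vorticity. As $\cK_D:L^q\to H$ is compact, $I_N$ tends to the identity in the operator norm from $H^{1,q}$ to $H$.

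Let $t_j=jT/N$ and $u_N(0)=\zeta_N$. On $[t_j,t_{j+1})$ let $u_N$ be the Yudovich solution of the unforced equations, and set
\[
u_N(t_{j+1})=u_N(t_{j+1}-)+I_NG\big(t_j,u_N(t_j)\big)\int_{t_j}^{t_{j+1}}\big(\varepsilon\,dW+h\,ds\big).
\]
Let $\Phi_t$ be the flow of $u_N$. Then $\curl u_N(t)=(\curl\zeta_N)\circ\Phi_t^{-1}+\om_\sharp(t)$, where
\[
\om_\sharp(t)\circ\Phi_t=\sum_{t_{j+1}\le t}\Big[A_N\curl G\big(t_j,u_N(t_j)\big)\int_{t_j}^{t_{j+1}}\big(\varepsilon\,dW+h\,ds\big)\Big]\circ\Phi_{t_{j+1}} .
\]
The map $\Phi_{t_{j+1}}$ preserves the measure and is known at time $t_j$. The part of this sum involving $W$ is therefore a stochastic integral in $L^q$. By \eqref{BDG}, (Cq)(i), the Cauchy--Schwarz inequality for the term in $h$, and Gronwall's lemma,
\begin{equation}\label{moments}
\EE\sup_{s\le t}\|\om_\sharp(s)\|_q^m\le C_mt^{m/2},\qquad m\ge2,
\end{equation}
uniformly in $N$. Chebyshev's inequality at dyadic times shows that the event
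\[
\mathcal E(t_0)=\big\{\|\om_\sharp(t)\|_q\le t^{1/3}\text{ for all }t\le t_0\big\}
\]
has probability at least $1-Ct_0^{1/3}$.

Let $\lfloor t\rfloor$ be the largest $t_j\le t$. We have
\begin{align*}
u_N(t)&=\zeta_N-\int_0^tB(u_N,u_N)\,ds+M_N(\lfloor t\rfloor),\\
M_N(t)&=\int_0^tI_NG\big(\lfloor s\rfloor,u_N(\lfloor s\rfloor)\big)\big(\varepsilon\,dW+h\,ds\big).
\end{align*}
By \eqref{moments}, $u_N$ is bounded in probability in $L^\infty(0,T;H^{1,q})$, and so is $B(u_N,u_N)$ in $L^\infty(0,T;H)$, since $q>2$. By Kolmogorov's criterion, $M_N$ is bounded in probability in $C^{1/3}([0,T];H^{1,q})$. Replacing $M_N(\lfloor t\rfloor)$ by $M_N(t)$ thus changes $u_N$ by a quantity tending to $0$ uniformly in probability, and gives a tight sequence in $C([0,T];H)$. Using (Cq)(ii), the usual Skorohod argument (see \cite{BP}) shows that a subsequence converges in law to a martingale solution in $H^{1,q}$. We denote its law by $\PP^\pm$. When $\varepsilon=0$ the construction is deterministic. When $G=0$ the $L^{p,\infty}$ norm of $\curl u_N$ is conserved.

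\smallskip\noindent{\bf Step 3:} (Verification of Condition (V).) We work on $\mathcal E(t_0)$. Split $\curl u_N$ into the transported chain $\om_c$, the transported truncations $\om^1$ of $\om_*$ and $\om^2$ of $\om_{**}$, and $\om_\sharp$. Let $Y$ be the trajectory issued from $x_*$, and set
\[
v=u_N-\cK\om_c=(\cK_D-\cK)\om_c+\cK_D\om^1+\cK_D\om^2+\cK_D\om_\sharp .
\]
After the change of variables $x\mapsto(x-x_*)/r$, $t\mapsto\kappa r^{-\beta}t$, Condition (V) requires
\begin{equation}\label{Vphys}
|v(t,x)-v(t,Y(t))|\le\delta\kappa\,\ell^{1-\beta},\qquad\ell=|x-Y(t)|+(\kappa t)^{1/\beta},
\end{equation}
for $t\le t_0$ and $|x-Y(t)|\le3Lr$. We take $r$ and $t_0$ so small that $\ell\le4Lr$ and that these balls and the chain stay in a fixed ball around $x_*$, compactly contained in $D$. Cutting off the stream function of $u_N$ outside that ball gives a field on $\RR^2$ to which Section \ref{s4} applies. We show that each of the four terms of $v$ contributes at most $\delta\kappa\ell^{1-\beta}/4$.

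For any $x,x'\in D$ and any $\ell\ge|x-x'|+(\kappa t)^{1/\beta}$,
\[
|\cK_D\om_\sharp(x)-\cK_D\om_\sharp(x')|\le Ct^{1/3}\ell^{1-2/q}\le Ct^{4/3-p/q}\,\ell^{1-\beta}.
\]
Since $q>3p/4$, this is small enough if $t_0$ is small. Only $t_0$ has to depend on $q$, $G$, $\varepsilon$ and $h$.

The term $\cK_D\om^2$ contributes at most $C\delta'\kappa\,\ell^{1-\beta}$, which fixes $\delta'$. The term $(\cK_D-\cK)\om_c$ is Lipschitz near $x_*$ with a constant independent of $r$, so it contributes at most $C\ell$.

It remains to estimate $\cK_D\om^1$. The function $\curl u_N-\om_\sharp$ is bounded in $L^{p,\infty}$ uniformly in $r$ and $N$. Together with the bound on $\om_\sharp$, this gives
\[
|u_N(t,x)-u_N(t,x')|\le C\big(|x-x'|+(\kappa t)^{1/\beta}\big)^{1-\beta}.
\]
Integrating along trajectories, we find $\Phi_t^{-1}\big(B(Y(t),\ell)\cap D\big)\subset B(x_*,C\ell)$ whenever $\ell\ge(\kappa t)^{1/\beta}$. By \eqref{maximal}, $\int_{B(Y(t),\ell)\cap D}|\om^1|^3dx\le C\ell^2$ for all such $\ell$. We apply the first bound in \eqref{kernel} and H\"older's inequality on $B(Y(t),2\ell)$, and the second bound on the dyadic annuli outside this ball. The contribution of $\cK_D\om^1$ is then at most $C\ell\log(1/\ell)$, with $C$ independent of $r$ and of the noise.

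Finally we fix $r$ so small that $C\ell\log(1/\ell)\le\delta\kappa\ell^{1-\beta}/4$ for $\ell\le4Lr$. This proves \eqref{Vphys}.

\smallskip
\noindent{\bf Step 4:} (Separation of the laws.) By \eqref{sym}, $\Om_{\eta a}(s_*)=\Om_a(0)$. We claim that
\begin{equation}\label{gap}
\inf\big\{\|\Om_a(0)-\Om_{a'}(0,\cdot-X)\|_\infty:\ a\in U_+,\ a'\in U_-,\ X\in\RR^2\big\}>0 .
\end{equation}
Otherwise, by compactness, $\Om_a(0)=\Om_{a'}(0,\cdot-X)$ for some such $a$, $a'$ and $X$. Both profiles are even, nonzero and compactly supported, so $X=0$. By uniqueness, $\Om_a=\Om_{a'}$ at all times, and \eqref{tangent} gives $a=a'$, a contradiction. The infimum in \eqref{gap} does not depend on $p$, so we may assume that it exceeds $2\rho^c$.

Let $\hat r_n=r\rho^n$ and $\hat\lambda_n=\kappa\hat r_n^{-\beta}$. For $u\in L^\infty(0,T;H^{1,q})$, let $f_n[u]$ be the solution of the transport equation whose datum is the $n$-th vortex of $\Xi_*$, extended by zero outside $D$. For large $n$, let $\mathcal A_n^\pm$ be the set of those $u$ for which there are $a\in U_\pm$ and $X\in\bar D$ with
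\[
\big\|\hat\lambda_n^{-1}f_n[u]\big(s_*/\hat\lambda_n,\,X+\hat r_n\,\cdot\big)-\Om_a(0)\big\|_\infty\le\rho^c .
\]
By \eqref{gap}, $\mathcal A_n^+\cap\mathcal A_n^-=\emptyset$. If $u^j\to u$ in $L^2(0,T;H)$ with a uniform bound in $L^\infty(0,T;H^{1,q})$, then $f_n[u^j](t)\to f_n[u](t)$ weakly-$*$ in $L^\infty$ for every $t$, by uniqueness for the transport equation. Hence the intersection of $\mathcal A_n^\pm$ with a closed ball of $L^\infty(0,T;H^{1,q})$ is closed in $L^2(0,T;H)$.

By Step 3 and Theorem \ref{chain}, on $\mathcal E(t_0)$ we have $u_N\in\mathcal A_n^\pm$ for all $n<N$ such that $\bar s/\hat\lambda_n\le t_0$. The portmanteau theorem and \eqref{moments} then give
\[
\PP^\pm\big(u\in\mathcal A_n^\pm\text{ for all $n$ such that }\bar s/\hat\lambda_n\le t_0\big)\ge1-Ct_0^{1/3}.
\]
Letting $t_0\to0$, we see that $\PP^\pm$ is carried by $\liminf_n\mathcal A_n^\pm$. These two sets are disjoint, and for every $t>0$ they are determined by the restriction of $u$ to $[0,t]$.
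\end{proof}

\section{Appendix}\label{App}

\subsection{Proof of Proposition \ref{linear}}
{\bf Step 1:} (The profile.) Let $\varpi_1$ and $\varpi_2$ be positive measures obtained by rescaling a fixed smooth bump to intervals $I_1$ and $I_2$ of length $\epsilon$, centered at $3^{-1/2}$ and $1$. Give $\varpi_1$ mass $1$, put $\varpi=\varpi_1-\varpi_2$, and choose the mass of $\varpi_2$ so that $\int r^2d\varpi=0$. This mass tends to $1/3$ as $\epsilon\to0$. The function $\Om(r)=\varpi((r,\infty))$ is smooth and has mean zero in the plane. Its angular velocity $A(r)$ tends to $1/3$ on $I_1$ and to $0$ on $I_2$.

\smallskip
\noindent{\bf Step 2:} (Reduction to eigenvalues.) The flow of $V$ has a gradient growing at most linearly in time, so the group generated by $-V\cdot\nabla$ on $\dot H^{-1}$ has norm at most $C(1+|s|)$. The operator $f\mapsto\cK f\cdot\nabla\Om$ is compact on $\dot H^{-1}$. A compact perturbation does not change the essential growth bound \cite[Proposition IV.2.12]{EN}. By \cite[Theorem V.3.1]{EN}, the spectrum of $\cL$ in $\{\Rea z\ge1/15\}$ therefore consists of finitely many eigenvalues of finite multiplicity, and $e^{s\cL}$ is $O(e^{s/14})$ on the complementary spectral subspace.

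The operator $\cL$ preserves angular modes and vanishes on radial functions. For $m\ge1$ and $f=f_0(r)e^{im\vartheta}$,
\begin{equation}\label{mode}
\cL f=-im\Big(Af_0-\frac{\Om'}r\psi_0\Big)e^{im\vartheta},\qquad\psi_0(r)=-\frac1{2m}\int_0^\infty k(r,r')^mf_0(r')\,r'dr',
\end{equation}
where $k(r,r')=\min(r/r',r'/r)$. Negative $m$ follow by conjugation. By \eqref{mode}, a generalized eigenfunction for an eigenvalue with $\Rea z>0$ is smooth and has the form $f_0=-\Om'g/r$. On $g\in L^2(\varpi_1+\varpi_2)$, the operator $\cL$ acts as
\[
T_mg=-imAg+\frac i2\int k(\cdot,r')^mg(r')\,d\varpi(r').
\]
Conversely, each eigenvector of $T_m$ with $\Rea z>0$ gives an eigenfunction of $\cL$.

\smallskip
\noindent{\bf Step 3:} (The spectrum.) Let $T_mg=zg$ and $N_j=\|g\|_{L^2(\varpi_j)}$. Multiply by $\bar g$, integrate against $\varpi_j$ and take real parts. The interaction of $I_j$ with itself drops out, and for $j=1,2$
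\[
|\Rea z|\,N_j^2\le\tfrac12\,\varpi_2(I_2)^{1/2}\Big(\sup_{I_1\times I_2}k\Big)^mN_1N_2 .
\]
Hence $|\Rea z|\le1/18+O(\epsilon)<1/15$ for all $m\ge3$ if $\epsilon$ is small.

For $m=1,2$, rescale $I_1$ and $I_2$ to a fixed interval. Then $T_m$ converges in operator norm as $\epsilon\to0$. The limit has purely imaginary spectrum on the functions having mean zero on each interval. On the functions which are constant on each interval, it acts as the matrix
\[
\frac i2\begin{pmatrix}1-2m/3&-3^{-1-m/2}\\3^{-m/2}&-1/3\end{pmatrix}.
\]
This matrix is nilpotent for $m=1$. For $m=2$ its eigenvalues are $\pm\frac1{6\sqrt3}-\frac i6$. Fix $\epsilon$ small. By continuity of the Riesz projections, the spectrum of $\cL$ in $\{\Rea z\ge1/15\}$ consists of two algebraically simple eigenvalues $\mu$ and $\bar\mu$, belonging to $m=2$ and $m=-2$, with $\mu$ close to $\frac1{6\sqrt3}-\frac i6$.

\smallskip
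\noindent{\bf Step 4:} (The coupling constants.) Let $\phi=\phi_0e^{2i\vartheta}$ be the eigenfunction for $\mu$, and let $\psi_0$ be given by \eqref{mode}. Then
\[
\psi_0''+\frac{\psi_0'}r-\frac{4\psi_0}{r^2}=\phi_0=\frac{2i\,\Om'\psi_0}{r(\mu+2iA)} .
\]
This differential equation is regular on $(0,\infty)$, and $\psi_0=-\frac1{4r^2}\int\phi_0(r')r'^3dr'$ for large $r$. As $\psi_0\not\equiv0$, we get $\int\phi_0r^3dr\ne0$, that is $\int\bar\phi\,y^2dy\neq0$.

Put $\chi_0=\psi_0/(\mu+2iA)$ and $\chi=\chi_0e^{-2i\vartheta}$, so that $2i\,\Om'\chi_0=r\phi_0$. The transpose of $\cL$ is $\chi\mapsto V\cdot\nabla\chi-\Delta^{-1}(r^{-1}\Om'\partial_\vartheta\chi)$, and it sends $\chi$ to $\mu\chi$. Since $\mu$ is simple, a nonzero multiple of $\chi$ represents the spectral projection. With this normalization, \eqref{semigroup} follows from Step 2. Finally, if $e=\overline{Ey}$ then $e\cdot\nabla\Om=r\Om'\Rea(Ee^{2i\vartheta})$. Hence $\Gamma(e)=c_*E$, where $c_*$ is a nonzero multiple of $\int\phi_0r^3dr$. \qed

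\subsection{Proof of Proposition \ref{orbit}}
We use Grenier's expansion \cite{Gr}. Let $\phi_{1,0}=\phi$ and $\phi_{0,1}=\bar\phi$. For $j+k\ge2$, define $\phi_{j,k}$ recursively by
\[
(j\mu+k\bar\mu-\cL)\phi_{j,k}=-\sum\cK\phi_{j',k'}\cdot\nabla\phi_{j-j',k-k'},
\]
the sum being over the pairs $(j',k')$ other than $(0,0)$ and $(j,k)$. The resolvent exists because $(j+k)\sigma>\sigma$. By \eqref{mode}, each $\phi_{j,k}$ is smooth, even, of mean zero and supported in $I_1\cup I_2$ in the radial variable. The real function
\[
\Om^J(s)=\Om+\sum_{1\le j+k\le J}e^{(j\mu+k\bar\mu)s}\phi_{j,k}
\]
solves the vorticity equation for $s\le0$, up to an error $O(e^{(J+1)\sigma s})$ in $\dot H^{-1}$ and in every $H^m$.

Let $w_l$ be the difference between $\cK\Om^J$ and the smooth Euler solution equal to $\cK\Om^J$ at time $-l$. For $s$ sufficiently negative, and as long as $\|w_l\|_{H^5}\le1$, the classical energy estimate reads
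\[
\frac d{ds}\|w_l\|_{H^5}\le C_V\|w_l\|_{H^5}+C_Je^{(J+1)\sigma s},
\]
where $C_V$ depends only on $V$. Choose $J\ge2$ with $J\sigma>C_V$. Then $\|w_l(s)\|_{H^5}\le Ce^{(J+1)\sigma s}$ on $[-l,s_J]$, with $C$ and $s_J$ independent of $l$. A subsequence converges, as $l\to\infty$, to an Euler solution on $(-\infty,s_J]$. It extends to all times by the global regularity theorem in dimension 2 \cite{MB}.

Its vorticity $\Om_1$ is even, belongs to $H^4\subset C^2$, and satisfies \eqref{tangent}. Since $V$ is tangent to circles, the radius of $\supp\Om_1(s)$ exceeds $3/2$ by at most $Ce^{\sigma s}$ for $s\le s_J$. We define $\Om_\alpha$ for $\alpha\neq0$ by \eqref{sym}, and set $\Om_0=\Om$. \qed

\end{document}
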